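# Non-uniqueness of finite-energy solutions for defocusing supercritical Schrödinger and wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ and every $p>\frac{d+2}{d-2}$ we construct finite-energy data for which the defocusing equation $iu_t+\Delta u=|u|^{p-1}u$ on $\mathbb R^d$ has a continuum of solutions. These solutions are strongly continuous in the energy space, conserve mass and energy, and are classical for $0<t\le T$. Consequently, finite-energy weak solutions are unique if and only if $p\le\frac{d+2}{d-2}$. For $d\ge2$ and $p>1+4/d$ we also obtain non-uniqueness in $C_tH^s$ for every $s$ below the scaling exponent. Finite-energy non-uniqueness also holds for the complex defocusing wave equation, for every energy-supercritical power.

## 1. Introduction

Let $F(u)=|u|^{p-1}u$ with $p>1$. We consider complex-valued solutions on $\mathbb R^d$ of

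$$iu_t+\Delta u=F(u),\tag{NLS}$$

$$u_{tt}-\Delta u+F(u)=0.\tag{NLW}$$

Put
$$\alpha=\frac2{p-1},\qquad s_c=\frac d2-\alpha,\qquad E(u)=\int\frac{|\nabla u|^2}2+\frac{|u|^{p+1}}{p+1}.$$
For (NLW) the energy also includes $\frac12\|u_t\|_2^2$. The equations are energy-supercritical when $s_c>1$, that is, when $d\ge3$ and $p>\frac{d+2}{d-2}$.

A *weak solution* is a weakly continuous distributional solution in $L^\infty_t(H^1\cap L^{p+1})$, with $u_t\in L^\infty_tL^2$ for (NLW). For every $p$ and all finite-energy data there is a global weak solution with $E(t)\le E(0)$. This is due to Segal [Se], Strauss [Sa] and Ginibre–Velo [GV]; see also [Ca]. Their uniqueness in the supercritical case is a long-standing problem, analogous to the uniqueness problem for Leray solutions.

### Previous results

* Weak solutions of (NLS) are unique when $s_c<1$ [GV, Ka]. Chen, Holmer and Shen [CHS] recently proved uniqueness when $s_c=1$ and $d=3,4$.
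* For $s_c>1$, a sufficiently regular solution is unique among weak solutions satisfying the energy inequality [St, MM]. For the cubic and quintic (NLS), uniqueness holds in $C_tH^{s_c}$ [CSZ].
* Below the scaling exponent there is norm inflation and loss of regularity [CCT, Le, AC]. Smooth solutions can blow up for certain supercritical pairs $(d,p)$ [MRRS, BCGS, CIP, SWZ]. These results do not give two solutions with the same datum.
* Non-uniqueness is known for the one-dimensional periodic cubic NLS [Ch, Pe] and for derivative wave equations [QZ], in classes so rough that the nonlinearity needs a generalized definition.

To my knowledge, no example of finite-energy non-uniqueness was known for (NLS) or (NLW), for any $d$ and $p$.

### New results

Assume $s_c>0$. Fix $0<\varepsilon<\frac12\min(1,s_c)$ and put $\beta=\frac d2+\varepsilon$. Given $A\ne0$ and $\mu>0$, call $u_0\in C^\infty(\mathbb R^d\setminus\{0\})$ *admissible* if:

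* $u_0=A|x|^{-\alpha-2i\mu}$ near the origin;
* $|\nabla^ju_0|\lesssim_j|x|^{-\beta-j}$ for $|x|\ge1$ and all $j\ge0$;
* unless $p$ is an odd integer, $u_0$ has no zeros and $|u_0|\gtrsim|x|^{-\beta}$ for $|x|\ge1$.

**Theorem 1.** *Let $d\ge2$ and $p>1+4/d$. There are $A\neq0$ and $\mu>0$ such that every admissible $u_0$ is the initial value of a continuum of distinct solutions of (NLS) on some interval $[0,T]$. Each of these solutions has the following properties.*

1. *It is classical on $(0,T]\times\mathbb R^d$, and $|u|\lesssim(t+|x|^2)^{-\alpha/2}$.*
2. *It belongs to $C([0,T];H^s\cap L^r)$ for all $s<s_c$ and $2\le r<d/\alpha$, and it conserves mass.*
3. *If $s_c>1$, it belongs to $C([0,T];H^1\cap L^{p+1})$, and $E(u(t))=E(u_0)$ on $[0,T]$.*

In particular, the Sobolev exponents in the uniqueness theorems of [CHS, CSZ] cannot be lowered on $\mathbb R^d$.

**Corollary 2.** *Let $d\ge3$. Weak solutions of (NLS) are unique for all finite-energy data if and only if $p\le\frac{d+2}{d-2}$. For larger $p$, uniqueness fails even among global weak solutions satisfying the energy inequality. If such a $p$ is an odd integer, it fails for a dense set of data in $H^1\cap L^{p+1}$.*

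**Theorem 3.** *Let $d\ge3$ and $p>\frac{d+2}{d-2}$. There are compactly supported radial data, smooth away from the origin, for which (NLW) has a continuum of distinct energy-conserving solutions with*
$$(u,u_t)\in C([0,T];(H^1\cap L^{p+1})\times L^2).$$

Our data are singular at one point. We make no claim about continuation after blow-up from smooth data, or about real-valued solutions of (NLW).

### Method

We follow the scenario of Jia and Šverák [JS], in which a linearly unstable forward self-similar solution produces non-uniqueness. It was carried out for the forced Navier–Stokes equations in [ABC] and for focusing heat equations in [GHLL]. The main difficulty here is to find an instability despite the defocusing sign.

We use self-similar solutions whose phase rotates rapidly in $\log t$. In the limit of fast rotation, both profile equations become $\Delta P+P=F(P)$. A radial solution with $P(0)$ slightly below $1$ contains a large spherical dark soliton, and dark solitons are transversally unstable [KuT, RT]. Sturm comparison turns this local effect into a sign change of a $2\times2$ determinant. This gives a non-radial eigenfunction with a prescribed growth rate (Section 2). Sections 3–5 construct the nonlinear solutions and localize them to finite energy.

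**Notation.** $F'(v)$ is the real differential of $F$, and function spaces are regarded as real vector spaces. We fix $n=d+2$ and a radial cutoff $\chi\in C_c^\infty(\{|x|<2\})$ equal to $1$ on $|x|\le1$.

## 2. Unstable profiles

We treat the Schrödinger case (S) and the wave case (W) together. For $h\in[0,1]$ and $\sigma>0$ define:

| | $g(r)$ | $K_\sigma(r)$ | $\gamma(r)$ | $\sigma_0$ |
|---|---|---|---|---|
| (S) | $r$ | $(1+h^2r^2+2ih\sigma)^{1/2}$ | $(1+h^2r^2)^{1/2}$ | $s_c$ |
| (W) | $h^{-1}\sinh hr$ | $1+ih\sigma$ | $e^{hr}$ | $s_c-\frac12$ |

We take the principal square root, and $g=r$ when $h=0$. Thus $|K_\sigma|\asymp\gamma$ in case (S) and $|K_\sigma|\asymp1$ in case (W). For an integer $\ell\ge0$ put $L=\ell+\frac{d-1}2$ and
$$\mathcal D_{\sigma,\ell}=\partial_r^2+(d-1)\frac{g'}g\partial_r-\frac{\ell(\ell+d-2)}{g^2}+\frac{(d-1)^2g''}{4g}+K_\sigma^2.$$
Then
$$g^{\frac{d-1}2}\,\mathcal D_{\sigma,\ell}\,g^{-\frac{d-1}2}=\partial_r^2+K_\sigma^2-L(L-1)g^{-2}.$$
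Consider the equations
$$\mathcal D_{\sigma_0,0}P=F(P),\qquad \mathcal D_{\sigma,\ell}Z=F'(P)Z.\tag{2.1}$$
Their *regular* solutions satisfy $P(0)=a$, $P'(0)=0$ and $Z\sim zr^\ell$ at the origin. They are constructed by the usual Picard iteration for $P$ and $g^{-\ell}Z$. They depend continuously on $(a,h)$ in $C^1$ on compact parts of the interval of existence, and $Z$ is real-linear in $z\in\mathbb C$.

**Proposition 4.** *Let $d\ge2$, $\sigma_0>0$ and $\sigma>0$. In either case there are $h>0$, $\ell\ge1$ and global regular solutions $P$ and $Z\not\equiv0$ of (2.1) such that, on $[0,\infty)$,*
$$|P|\asymp\gamma^{-\alpha},\qquad |P'|\lesssim|K_\sigma|\gamma^{-\alpha},\qquad |Z|+\frac{|Z'|}{|K_\sigma|}\lesssim|K_\sigma|^{-1/2}\gamma^{-\sigma-\frac{d-1}2}.$$

Put $m=\min(2,(d-1)/\alpha)$. Since $\alpha<d/2$ and $d\ge2$, we have $m>1$.

### 2.1. The profile at $h=0$

For $h=0$ and $0\le a<1$, the function $P$ is real and solves
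$$P''+\frac{d-1}rP'+P-|P|^{p-1}P=0.$$
These solutions are studied in [MMP]. We need the following bound, uniformly for $a$ in compact subsets of $[0,1)$:
$$|P|\le a,\qquad |P|+|P'|\lesssim\langle r\rangle^{-(d-1)/2}.\tag{2.2}$$

To prove it, let $\Phi(P)=\frac12P^2-\frac1{p+1}|P|^{p+1}$ and $H=\frac12P'^2+\Phi(P)$. Then $H'=-\frac{d-1}rP'^2$. Hence $P$ is global, $|P|\le a$, and $H\asymp P^2+P'^2$.

For large $r$, the quantity $\tilde H=H+\frac{d-1}{2r}PP'$ is comparable to $H$ and satisfies
$$\tilde H'=-\frac{d-1}{2r}\left(P'^2+P^2-|P|^{p+1}\right)+O(r^{-2}\tilde H).$$
First this gives $\tilde H'\le-c\tilde H/r$, so $P$ decays like a power of $r$. Inserting that decay gives $\tilde H'=\left(-\frac{d-1}r+O(r^{-1-c'})\right)\tilde H$ for some $c'>0$. This proves (2.2).

### 2.2. A phase difference equal to $\pi$

Still with $h=0$, the equation for $Z$ splits into real and imaginary parts. The solutions with $z=1$ and $z=i$ are $r^{-(d-1)/2}\psi_+$ and $ir^{-(d-1)/2}\psi_-$, where $\psi_\pm\sim r^L$ at $0$ and
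$$\psi_\pm''=V_\pm\psi_\pm,\qquad V_\pm=\frac{L(L-1)}{r^2}-1+c_\pm|P|^{p-1},\qquad c_+=p,\quad c_-=1.$$
Write $(\psi_\pm,\psi_\pm')=\rho_\pm(\sin\vartheta_\pm,\cos\vartheta_\pm)$ with $\rho_\pm>0$ and $\vartheta_\pm(0+)=0$. Then
$$\vartheta_\pm'=1-(1+V_\pm)\sin^2\vartheta_\pm,\qquad(\log\rho_\pm)'=(1+V_\pm)\sin\vartheta_\pm\cos\vartheta_\pm.\tag{2.3}$$
By (2.2), $1+V_\pm=O(r^{-m})$ at infinity. Therefore $\rho_\pm$ have positive limits, and
$$\delta_\ell(a)=\lim_{r\to\infty}(\vartheta_--\vartheta_+)$$
exists and is continuous on $[0,1)$. Clearly $\delta_\ell(0)=0$.

**Lemma 5.** *There are $\ell\ge1$ and $a_1\in(0,1)$ with $\delta_\ell(a_1)=\pi$.*

*Proof.* The angle equation is $\pi$-periodic, and $V_-\le V_+$. So the inequality $\vartheta_-\ge\vartheta_++\pi$ persists once it holds at one radius. By the intermediate value theorem, it suffices to obtain this inequality for some $\ell$, $a$ and $r$.

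*The dark soliton.* For $0<a<1$, the function $\psi=r^{(d-1)/2}P$ solves $\psi''=(-1+o(1))\psi$. Thus $P$ has a first zero $R=R_a$, and the equation gives $P'<0$ on $(0,R]$. Since $P\equiv1$ when $a=1$, we have $R\to\infty$ as $a\to1$.

Since $|P'|\le1$ and $\int_0^R|P'|\le1$, for any $r_0<R$ we have
$$\Phi(1)\ge H(R)\ge H(r_0)-(d-1)/r_0.$$
Letting $a\to1$ and then $r_0\to\infty$ shows that $H(R)\to\Phi(1)$. Consequently $P(R+s)\to k(s)$ locally uniformly, where
$$k''+k-|k|^{p-1}k=0,\qquad k(0)=0,\qquad k'(0)=-\sqrt{2\Phi(1)}.$$
This solution has $k'<0$ and converges exponentially to $-1$.

For a small $\xi>0$ to be fixed, choose $\ell=\ell_a$ so that $L/R\to\xi$. Then, locally uniformly,
$$V_\pm(R+s)\to\xi^2-1+c_\pm|k(s)|^{p-1}.\tag{2.4}$$

*The angles at $R$.* The function $-r^{(d-1)/2}P'$ is positive on $(0,R]$ and solves the $+$ equation with $\ell=1$. Its logarithmic derivative at $R$ is $-\frac{d-1}{2R}$. Apply Sturm comparison to this function and $\psi_+$. Since $V_-\le L(L-1)r^{-2}$, we can also compare $\psi_-$ with $r^L$. With $\operatorname{arccot}$ taking values in $(0,\pi)$, we obtain
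$$\vartheta_+(R)\le\frac\pi2+o(1),\qquad\vartheta_-(R)\ge\operatorname{arccot}\xi-o(1).\tag{2.5}$$

*The limit equations.* Let $\phi_\pm$ solve
$$\phi_\pm''=(\xi^2-1+c_\pm|k|^{p-1})\phi_\pm,\qquad\phi_\pm(0)=1,\quad\phi_+'(0)=0,\quad\phi_-'(0)=\xi.$$
Let $\hat\vartheta_\pm$ be their angles, starting in $(0,\pi)$.

If $\xi=0$, then $\phi_-$ is strictly concave as long as it is positive, so it changes sign. Fix $\xi>0$ small enough that it still changes sign. Its potential converges exponentially to $\xi^2$, so $\phi_-'/\phi_-$ tends to $\xi$ or $-\xi$. Hence
$$\hat\vartheta_-(\infty)\ge\pi+\operatorname{arccot}\xi.$$

The positive function $\phi=-k'$ solves the $+$ equation with $\xi=0$, and $\phi'(0)=0$. Thus
$$\phi_+'\phi-\phi_+\phi'=\xi^2\int_0^s\phi_+\phi.$$
It follows that $\phi_+>0$ and that this Wronskian is positive and increasing for $s>0$. As $(\phi,\phi')\to0$, the solution $\phi_+$ cannot be the decaying one. Therefore
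$$\hat\vartheta_+(\infty)=\operatorname{arccot}\sqrt{\xi^2+p-1}<\operatorname{arccot}\xi.$$

So $\hat\vartheta_-(s_1)>\hat\vartheta_+(s_1)+\pi$ for some $s_1>0$. The angle flow is monotone in its initial value and continuous in the potential. By (2.4) and (2.5), $\vartheta_->\vartheta_++\pi$ at $R+s_1$ when $a$ is close to $1$. ∎

### 2.3. Proof of Proposition 4

Fix $\ell$ and $a_1$ from Lemma 5, and let $a\in[0,a_1]$.

*Amplitudes.* Let $K=K_{\sigma'}$ with $\sigma'\in\{\sigma_0,\sigma\}$, and put
$$\Theta=\int_0^rK,\qquad e_\pm=K^{-1/2}e^{\pm i\Theta}.$$
Then $e_\pm''+(K^2-\varpi)e_\pm=0$, where $\varpi=K^{1/2}(K^{-1/2})''$. Uniformly in $h$,
$$|K|\ge1,\qquad\operatorname{Im}K\ge0,\qquad|\varpi|\lesssim r^{-2},\qquad e^{\operatorname{Im}\Theta}\asymp\gamma^{\sigma'}.$$
In case (S), the last estimate follows from $K=\gamma+ih\sigma'/\gamma+O(h^2\gamma^{-3})$.

Given a function $\psi$, define $X$ and $Y$ by
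$$(\psi,\psi')=X\,(e_-,e_-')+Ye^{-2i\Theta}(e_+,e_+').$$
In particular $\psi=e_-(X+Y)$. Put $N=|X|+|Y|$. If $|\psi''+(K^2-\varpi)\psi|\le V|\psi|$, variation of constants gives
$$|X'|+|Y'-2iKY|\le VN,\qquad\text{and hence}\qquad N'\le VN.\tag{2.6}$$

*Uniform bounds.* Take $\psi=g^{(d-1)/2}P$ and $\sigma'=\sigma_0$. In both cases $|e_-|\asymp\gamma^{(d-1)/2-\alpha}$, $\gamma/g\lesssim r^{-1}+h$ and $\gamma\gtrsim1+hr$. So for $r\ge1$,
$$|P|^{p-1}\lesssim(\gamma/g)^{(d-1)/\alpha}\gamma^{-2}N^{p-1}\lesssim r^{-m}N^{p-1}.$$
Thus (2.6) holds with $V=Cr^{-m}(1+N^{p-1})$, where $C$ does not depend on $h$.

When $h=0$, (2.2) gives $N\le N_0$ on $[1,\infty)$ for some $N_0>0$. Choose $r_1\ge 1$ so that
$$C\left(1+(4N_0)^{p-1}\right)\int_{r_1}^\infty r^{-m}\,dr<\log2.$$
By continuous dependence, there is $h_0>0$ such that for $h\le h_0$ the solution exists up to $r_1$ and $N\le2N_0$ on $[1,r_1]$. By (2.6) and a continuity argument, it is global and $N\le4N_0$ on $[1,\infty)$.

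It follows that (2.6) holds for $\psi=g^{(d-1)/2}Z$ and $\sigma'=\sigma$, with $V\lesssim r^{-m}$ uniformly. Hence $X(r)$ converges as $r\to\infty$, uniformly in $(a,h)\in[0,a_1]\times[0,h_0]$.

*The determinant.* Let $X_1$ and $X_i$ be these limits for $z=1$ and $z=i$. Then
$$D(a,h)=\operatorname{Im}(\overline{X_1}X_i)$$
is continuous. When $h=0$ we have $X=\frac12e^{ir}(\psi+i\psi')$, and so
$$D(a,0)=\tfrac14\rho_+(\infty)\rho_-(\infty)\cos\delta_\ell(a).$$
Thus $D(0,h)>0>D(a_1,h)$ for small $h>0$. Fix such an $h$, and choose $a\in(0,a_1)$ with $D(a,h)=0$. Then $X_1$ and $X_i$ are linearly dependent over $\mathbb R$. So some regular solution $Z\not\equiv0$ has $X(\infty)=0$.

*Decay of $Z$.* Whenever $X(\infty)=0$, (2.6) gives $|X(r)|\lesssim N(r)\int_r^\infty V$. Hence $|X|\le|Y|$ for large $r$, and then
$$|(Ye^{-2i\Theta})'|\le2V|Ye^{-2i\Theta}|.$$
Thus $Ye^{-2i\Theta}$ is bounded, and
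$$|\psi|+|\psi'|/|K|\lesssim|e_+|.\tag{2.7}$$
This is the required bound on $Z$.

*Bounds on $P$.* For $\psi=g^{(d-1)/2}P$, the equation gives
$$\operatorname{Im}(\bar\psi\psi')(r)=-2h\sigma_0\int_0^r|\psi|^2.$$
So $P$ has no zeros. Also $X(\infty)\ne0$ for this $\psi$, since otherwise (2.7) would give $\bar\psi\psi'\to0$. Finally $Y\to0$ by (2.6), because $\int^\infty\operatorname{Im}K=\infty$. Therefore $|\psi|\asymp|e_-|$ and $|\psi'|\lesssim|Ke_-|$ for large $r$. These are the required bounds on $P$. ∎

## 3. Two lemmas for the nonlinear problem

The first lemma is a version of the standard unstable manifold construction.

**Lemma 6.** *Let $S(\tau)$ be a strongly continuous semigroup on a real Hilbert space. Suppose that $S(1)$ has an eigenvalue $e^\lambda>1$ and is a compact perturbation of an operator with spectral radius less than $e^\lambda$. Let $e^\Lambda$ be the spectral radius of $S(1)$.*

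*Let $\mathcal N(\tau,w)$ be continuous for $\tau$ sufficiently negative and $w$ small, with*
$$\|\mathcal N(\tau,0)\|\lesssim e^{(\Lambda+1)\tau},\qquad\|\mathcal N(\tau,w)-\mathcal N(\tau,\tilde w)\|\lesssim(e^\tau+\|w\|+\|\tilde w\|)\|w-\tilde w\|.$$
*Then on some interval $(-\infty,\tau_0]$ there is a continuum of distinct continuous solutions of*
$$w(\tau)=S(\tau-\tau')w(\tau')+\int_{\tau'}^\tau S(\tau-s)\mathcal N(s,w(s))\,ds\qquad(\tau'\le\tau),$$
*all satisfying $\|w(\tau)\|\lesssim e^{\lambda\tau}$.*

*Proof.* We have $\Lambda\ge\lambda$. By the Fredholm alternative, the complexification of $S(1)$ has an eigenvalue of modulus $e^\Lambda$. So there is a real invariant subspace of dimension one or two on which $e^{-\Lambda}S(1)$ is similar to an orthogonal map. Iterating backwards in this subspace gives an orbit $\eta(\tau)$ of $S$, defined for all $\tau\in\mathbb R$, with $\|\eta(\tau)\|\asymp e^{\Lambda\tau}$.

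Put $\nu=\frac12\min(1,\Lambda)$. Then $\|S(\tau)\|\lesssim e^{(\Lambda+\nu)\tau}$ for $\tau\ge0$. For $b\in[-1,1]$ consider
$$\phi(\tau)=\int_{-\infty}^\tau S(\tau-s)\mathcal N(s,b\eta(s)+\phi(s))\,ds$$
in the unit ball of the norm $\sup_{\tau\le\tau_0}e^{-(\Lambda+\nu)\tau}\|\phi(\tau)\|$. On this ball, $\mathcal N$ has size $O(e^{(\Lambda+2\nu)s})$ and Lipschitz constant $O(e^{2\nu s})$. Hence the map is a contraction of the ball if $\tau_0$ is sufficiently negative, uniformly in $b$. The solutions $w=b\eta+\phi$ are distinct, since $\phi=o(e^{\Lambda\tau})$. ∎

Now let $(\Omega,\omega)$ be either $(\mathbb R^d,\langle y\rangle)$ or $(B,(1-|y|)^{-1})$, where $B$ is the unit ball. Let $\mathcal H$ be the Hilbert space with norm
$$\|f\|_{\mathcal H}^2=\sum_{j\le n}\|\omega^{n-j}\nabla^jf\|_{L^2(\Omega)}^2.$$
In the second case $\mathcal H=H^n_0(B)$, by Hardy's inequality. Leibniz's rule shows that
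$$|\nabla^jV|\le M\omega^j\ \ (j\le n)\quad\Longrightarrow\quad\|Vf\|_{\mathcal H}\lesssim M\|f\|_{\mathcal H}.\tag{3.1}$$
Sobolev's inequality on the ball with center $y$ and radius $1/(2\omega(y))$ gives
$$|\nabla^jf|\lesssim\omega^{j+d/2-n}\|f\|_{\mathcal H}\qquad(j\le n/2).\tag{3.2}$$

**Lemma 7.** *Let $\mathfrak m$ be a function with $\omega^{d/2-n}\lesssim\mathfrak m\lesssim1$, and suppose $|\nabla^jv|\lesssim\mathfrak m\,\omega^j$ for $j\le n$. Unless $p$ is an odd integer, suppose also $|v|\gtrsim\mathfrak m$. Put $N_v(w)=F(v+w)-F(v)-F'(v)w$. Then, for small $w,\tilde w\in\mathcal H$,*
$$\|N_v(w)-N_v(\tilde w)\|_{\mathcal H}\lesssim(\|w\|_{\mathcal H}+\|\tilde w\|_{\mathcal H})\|w-\tilde w\|_{\mathcal H}.$$
*The constants depend only on $d$, $p$ and the constants in the hypotheses.*

*Proof.* With $w_s=\tilde w+s(w-\tilde w)$, the difference equals
$$\int_0^1\!\!\int_0^1F''(v+s'w_s)[w_s,w-\tilde w]\,ds'\,ds.$$
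By (3.2), $|w_s|\ll\mathfrak m$. So under either hypothesis $|F^{(l)}(v+s'w_s)|\lesssim\mathfrak m^{p-l}$.

A derivative of order $j\le n$ of the integrand is a sum of terms in which $F^{(l)}$ acts on $l$ factors, of total order $j$. One factor is a derivative of $w_s$, one is a derivative of $w-\tilde w$, and the others are derivatives of $v$ or $s'w_s$.

Among the factors not coming from $v$, select one of highest order $j_*$. The remaining such factors have order at most $n/2$, so (3.2) applies to them. The selected factor is then multiplied by at most $C\mathfrak m^{p-1}\omega^{j-j_*}$ times the $\mathcal H$ norms of those remaining functions. Multiply by $\omega^{n-j}$ and take the $L^2$ norm. ∎

## 4. Proof of Theorem 1

### 4.1. The self-similar solution and its linearization

Apply Proposition 4 in case (S) with $\sigma=n+1$. Put
$$\mu=\frac1{4h},\qquad\zeta=\alpha+2i\mu,\qquad\lambda=\frac{n+1-s_c}2.$$
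In the variables $u=t^{-\zeta/2}v(\tau,y)$, $\tau=\log t$, $y=x/\sqrt t$, equation (NLS) becomes
$$iv_\tau+\mathcal Av=F(v),\qquad\mathcal A=\Delta-\tfrac i2(y\cdot\nabla+\zeta).$$
Let $\mathcal Y\ne0$ be a real spherical harmonic of degree $\ell$, and define
$$Q=\mu^{\alpha/2}e^{i|y|^2/8}P(\sqrt\mu|y|),\qquad W=e^{i|y|^2/8}Z(\sqrt\mu|y|)\,\mathcal Y(y/|y|).$$
Since $e^{-i|y|^2/8}\mathcal Ae^{i|y|^2/8}=\Delta+\mu+\frac{|y|^2}{16}+\frac{is_c}2$, the equations (2.1) say that
$$\mathcal AQ=F(Q),\qquad(\mathcal A+i\lambda)W=F'(Q)W.$$
As $Q$ has no zeros, both functions are smooth. Proposition 4 and repeated differentiation of the radial equations give
$$|Q|\asymp\langle y\rangle^{-\alpha},\quad|\nabla^jQ|\lesssim\langle y\rangle^{j-\alpha},\quad|\nabla^jF'(Q)|\lesssim\langle y\rangle^{j-2},\quad|\nabla^jW|\lesssim\langle y\rangle^{j-\frac d2-n-1}.\tag{4.1}$$
In particular $W\in\mathcal H$, where $\Omega=\mathbb R^d$.

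The free flow is
$$S_0(\tau)f(y)=e^{\zeta\tau/2}\left(e^{i(e^\tau-1)\Delta}f\right)(e^{\tau/2}y).$$
The identity $xe^{it\Delta}=e^{it\Delta}(x-2it\nabla)$ shows that it is strongly continuous on $\mathcal H$, with
$$\|S_0(\tau)\|\lesssim e^{(n-s_c)\tau/2}=e^{(\lambda-1/2)\tau}\qquad(\tau\ge0).$$
The operator $\mathcal B=-iF'(Q)$ is bounded on $\mathcal H$ by (3.1). So the linearized equation defines a semigroup $S$, with $S(\tau)W=e^{\lambda\tau}W$ and
$$S(1)-S_0(1)=\int_0^1S(1-\tau)\mathcal BS_0(\tau)\,d\tau.\tag{4.2}$$

The operator (4.2) is compact. Indeed, let $f_j\rightharpoonup0$ in $\mathcal H$, so that $f_j\to0$ in $L^2$. By local smoothing [CS], $S_0(\cdot)f_j$ is bounded in $L^2(0,1;H^{n+1/2}(B_R))$ for each $R$. By interpolation it tends to zero in $L^2(0,1;H^n(B_R))$. Compactness follows, because (4.1) gives
$$\|\mathcal Bf\|_{\mathcal H}\le C_R\|f\|_{H^n(B_R)}+CR^{-2}\|f\|_{\mathcal H}.$$
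Thus $S$ satisfies the hypotheses of Lemma 6.

### 4.2. The expansion at infinity

For a function $f(t,x,\varphi)$, write $[f](t,x)=f(t,x,|x|^2/4t)$. Then $\nabla[f]=[(\nabla+\frac x{2t}\partial_\varphi)f]$ and $(i\partial_t+\Delta)[f]=[\mathcal Pf]$, where
$$\mathcal P=\frac{|x|^2}{4t^2}(\partial_\varphi^2-i\partial_\varphi)+\frac1t\left(it\partial_t+\left(x\cdot\nabla+\tfrac d2\right)\partial_\varphi\right)+\Delta.\tag{4.3}$$
Write the self-similar solution as
$$U=t^{-\zeta/2}Q(x/\sqrt t)=|x|^{-\zeta}q(\theta),\qquad\theta=|x|^2/4t.$$
By (4.1), for $\theta\ge1$ we have $|q|\asymp1$ and all derivatives of $q$ are bounded. By (4.3),
$$q''+\left(\frac\kappa\theta-i\right)q'=\frac{G(q)}{4\theta^2},\qquad\kappa=\frac d2-\zeta,\qquad G(q)=F(q)+\zeta(d-2-\zeta)q.\tag{4.4}$$
Note that $\operatorname{Re}\kappa=s_c$.

Call a finite linear combination of terms $e^{ik\theta}\theta^{-z}(\log\theta)^l$, with $k\in\mathbb Z$ and $l\in\mathbb N_0$, a *good sum* if each term satisfies
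$$\operatorname{Re}z\ge\min(1,s_c),\qquad\text{and}\qquad\operatorname{Re}z\ge s_c\ \text{ when }k\ne0.$$
Good sums are closed under products and conjugation.

**Lemma 8.** *There is $A\ne0$ such that, for every $J$, $q-A$ is a good sum plus a remainder which is $O(\theta^{-J})$ together with all its derivatives.*

*Proof.* From (4.4),
$$q'=e^{i\theta}\theta^{-\kappa}\left(C+\tfrac14\int_1^\theta e^{-is}s^{\kappa-2}G(q)\,ds\right).\tag{4.5}$$
Hence $q'=O(\theta^{-\varepsilon})$. By (4.4), $(q+iq')'$ is therefore integrable, and for some $A$,
$$q=A-iq'-i\int_\theta^\infty\left(\frac{G(q)}{4s^2}-\frac{\kappa q'}s\right)ds.\tag{4.6}$$
So $q=A+O(\theta^{-\varepsilon})$, and $A\ne0$ since $|q|\asymp1$.

Suppose that $q-A$ is a good sum up to $O(\theta^{-J})$, for some $J>0$. Taylor expansion at $A$ shows that the same is true of $G(q)-G(A)$.

Insert this expansion in (4.5). Integrate a term with indices $(k,z)$ explicitly if $k=1$, and by parts otherwise. Up to an error of arbitrarily high order, it contributes terms with indices $(k,z+j)$, $j\ge1$, and a multiple of $e^{i\theta}\theta^{-\kappa}$. The same applies to the constant $G(A)$. The remainder contributes a multiple of $e^{i\theta}\theta^{-\kappa}$ plus $O(\theta^{-J-1/2})$.

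Thus $q'$ is a good sum up to $O(\theta^{-J-1/2})$, and by (4.6) so is $q-A$. Induction gives the expansion to every order. All derivatives of the remainders are bounded. Expanding to order $2J$ and applying the Landau–Kolmogorov interpolation inequality on unit intervals gives the derivative estimates. ∎

This fixes the constants $A$ and $\mu$ of Theorem 1.

### 4.3. A localized approximate solution

Let $u_0$ be admissible. The symmetry $u\mapsto c^\zeta u(c^2t,cx)$, $c>0$, allows us to assume that $u_0=A|x|^{-\zeta}$ on $|x|\le2$. Put
$$\varrho=(t+|x|^2)^{1/2},\qquad M=\varrho^{-\alpha}\langle x\rangle^{\alpha-\beta}.$$

**Lemma 9.** *For every $N\ge1$ there are $T>0$ and a smooth function $u_*$ on $(0,T]\times\mathbb R^d$ with the following properties.*

1. *$u_*=U$ on $|x|\le1$, and $u_*(t,x)\to u_0(x)$ as $t\to0$ for $x\ne0$.*
2. *$|\nabla^ju_*|\lesssim M(\varrho/t)^j$ for all $j$. Unless $p$ is an odd integer, $|u_*|\gtrsim M$.*
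3. *The error $\mathcal E=(i\partial_t+\Delta)u_*-F(u_*)$ satisfies $|\nabla^j\mathcal E|\lesssim t^N|x|^{-N}\mathbf 1_{|x|\ge1}$ for $j\le n$.*
4. *$\sup_t\|u_*(t)\|_{H^s}<\infty$ for every $s<s_c$.*

*Proof.* **Step 1: an approximate inverse of $\mathcal P$.** Let $\mathcal S^{a,b}$ consist of the smooth functions $f(t,x,\varphi)$, $0<t\le T$, which are $2\pi$-periodic in $\varphi$, vanish for $|x|\le1$, and satisfy
$$|(t\partial_t)^k\partial_\varphi^l\nabla^jf|\lesssim_{k,l,j}t^a|x|^{-d/2-b-j}\qquad\text{for all }k,l,j.$$
Let $a>b>0$. For $f=\sum_k\hat f_k(t,x)e^{ik\varphi}\in\mathcal S^{a-1,b}$, define
$$\mathcal Tf=-i\int_0^t\hat f_0(s,x)\,ds-ite^{i\varphi}\int_0^1s^{d/2}\hat f_1(st,sx)\,ds+\frac{4t^2}{|x|^2}\sum_{k\ne0,1}\frac{\hat f_ke^{ik\varphi}}{k-k^2}.$$
The second integral and its derivatives are controlled by $\int_0^1s^{a-b-1}ds<\infty$.

On the modes $k=0,1$, the first term of (4.3) vanishes and $\mathcal T$ inverts the second. On the other modes, $\mathcal T$ inverts the first term and takes values in $\mathcal S^{a+1,b+2}$. Hence
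$$\mathcal T:\mathcal S^{a-1,b}\to\mathcal S^{a,b},\qquad I-\mathcal P\mathcal T:\mathcal S^{a-1,b}\to\mathcal S^{a,b+2}.\tag{4.7}$$
Both operators commute with $\partial_\varphi$.

**Step 2: the initial error.** Fix an integer $J\ge N+n+1$. In the expansion of $U$ given by Lemma 8, drop the remainder and replace each $e^{ik\theta}$ by $e^{ik\varphi}$. Call the result $\tilde U(t,x,\varphi)$.

On $\frac12\le|x|\le2$ we have $\nabla^j(U-[\tilde U])=O(t^{J-j})$. On the same set,
$$\tilde U-u_0=O(t^{2\varepsilon}),\qquad\partial_\varphi\tilde U=O(t^a)\quad\text{for all }a<s_c,$$
and these two bounds persist under $t\partial_t$, $\nabla$ and $\partial_\varphi$. Put $\Psi_0=\chi\tilde U+(1-\chi)u_0$ and
$$R_0=(\Delta\chi)\tilde U+2\nabla\chi\cdot\left(\nabla+\frac x{2t}\partial_\varphi\right)\tilde U+\Delta((1-\chi)u_0)+\chi F(\tilde U)-F(\Psi_0).$$
This vanishes for $|x|\le1$ and equals $\Delta u_0-F(u_0)$ for $|x|\ge2$. Therefore, for small $T$, the following holds with $j=0$:
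$$R_j\in\mathcal S^{2\varepsilon+j-1,\,\varepsilon+j},\qquad\partial_\varphi R_j\in\mathcal S^{a-1,b}\quad\text{whenever }0<b<a<s_c.\tag{4.8}$$

**Step 3: iteration.** Define
$$f_j=-\mathcal TR_j,\qquad\Psi_{j+1}=\Psi_j+f_j,\qquad R_{j+1}=(I-\mathcal P\mathcal T)R_j-F(\Psi_{j+1})+F(\Psi_j).$$
Assume (4.8) up to the index $j$. By (4.7), $f_j\in\mathcal S^{2\varepsilon+j,\varepsilon+j}$ and $\partial_\varphi f_j\in\mathcal S^{a,b}$.

On $|x|\ge1$ and for $0\le s\le1$, the function $\Psi_j+sf_j-u_0$ obeys the bounds of $\mathcal S^{2\varepsilon,\varepsilon}$. In particular it is $O(t^{2\varepsilon}|x|^{-\beta})$. After decreasing $T$, admissibility and the inequality $\beta(p-1)>2$ give
$$F'(\Psi_j+sf_j)=O(|x|^{-2}),$$
and this bound persists under $t\partial_t$, $|x|\nabla$ and $\partial_\varphi$.

Hence $F(\Psi_{j+1})-F(\Psi_j)\in\mathcal S^{2\varepsilon+j,\varepsilon+j+2}$. Its $\varphi$-derivative lies in $\mathcal S^{a,b}$, since $\partial_\varphi F(\Psi)=F'(\Psi)\partial_\varphi\Psi$. Together with (4.7), this proves (4.8) for $j+1$.

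Set
$$f=f_0+\dots+f_{J-1},\qquad u_*=\chi U+(1-\chi)u_0+[f].$$
Properties 1 and 2 follow from (4.1), Lemma 8 and $f\in\mathcal S^{2\varepsilon,\varepsilon}$.

Since $U$ solves (NLS),
$$\mathcal E=(\Delta\chi)U+2\nabla\chi\cdot\nabla U+\Delta((1-\chi)u_0)+\chi F(U)+[\mathcal Pf]-F(u_*).$$
Replacing $U$ by $[\tilde U]$ throughout this expression gives $[R_J]$. The replacement only affects $1\le|x|\le2$, where it causes a change $O(t^{J-n-1})$ in $C^n$. Also $|\nabla^j[R_J]|\lesssim t^{J-1-j}|x|^{j-J}$ by (4.8). This proves property 3.

**Step 4: Sobolev bounds.** Let $0\le s<s'<s_c$. Separating the non-oscillating terms in Lemma 8, we can write $Q=Q^\flat+Q^\sharp$ with
$$|\nabla^jQ^\flat|\lesssim\langle y\rangle^{-\alpha-j},\qquad|\nabla^jQ^\sharp|\lesssim\langle y\rangle^{j-\alpha-2s'}.$$
Split $f$ into its mean in $\varphi$ and the rest. The rest lies in $\mathcal S^{s',s'}$, by the bounds on $\partial_\varphi f$. Since $\alpha+s'<d/2$, we obtain $u_*=u^\flat+u^\sharp$ with
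$$|\nabla^ju^\flat|\lesssim M\varrho^{-j},\qquad|\nabla^ju^\sharp|\lesssim\varrho^{-d/2}(\varrho/t)^{j-s'}\qquad\text{for all }j.$$
Take a smooth partition of unity adapted to the regions $\varrho\asymp R=2^k\sqrt t$, $k\ge0$. By interpolation, the corresponding piece of $u_*$ has $H^s$ norm at most
$$C\min(R^{s_c-s},R^{-\varepsilon})+C(R/t)^{s-s'}.$$
The sum over $k$ is bounded uniformly in $t$. ∎

### 4.4. The exact solutions

Apply Lemma 9 with $N>\max(2\Lambda+2,\,n+d/2)$, where $e^\Lambda$ is the spectral radius of $S(1)$. Put
$$v_*=t^{\zeta/2}u_*(t,\sqrt t\,y),\qquad\tilde{\mathcal E}=t^{1+\zeta/2}\mathcal E(t,\sqrt t\,y).$$
Then $v_*+w$ is a solution precisely when $w_\tau=(i\mathcal A+\mathcal B)w+\mathcal N(\tau,w)$, where
$$\mathcal N(\tau,w)=-i\left\{(F'(v_*)-F'(Q))w+N_{v_*}(w)-\tilde{\mathcal E}\right\}.$$
We check the hypotheses of Lemma 6.

* Property 3 gives $\|\tilde{\mathcal E}\|_{\mathcal H}\lesssim e^{N\tau/2}$.
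* By property 2, Lemma 7 applies uniformly in $\tau$ with $\mathfrak m=\langle y\rangle^{-\alpha}\langle\sqrt t\,y\rangle^{\alpha-\beta}$. Indeed, $\mathfrak m\ge\langle y\rangle^{-\beta}\ge\langle y\rangle^{d/2-n}$.
* The coefficient $F'(v_*)-F'(Q)$ is supported in $|y|\ge e^{-\tau/2}$, and its derivatives of order $j$ are $O(\langle y\rangle^{j-2})$. By (3.1), its operator norm is $O(e^\tau)$.

Continuity in $\tau$ follows from dominated convergence. Lemma 6 now gives a continuum of distinct solutions
$$u=u_*+t^{-\zeta/2}w(\log t,x/\sqrt t)$$
on a common interval $(0,T]$. By scaling,
$$\|u(t)-u_*(t)\|_{H^n}\lesssim t^{(s_c-n)/2+\lambda}=t^{1/2}.\tag{4.9}$$

Since $n>d/2+2$, the solutions are classical for $t>0$. Their pointwise bound follows from Lemma 9 and (3.2).

Set $u_*(0)=u_0$. The majorant $|x|^{-\alpha}\langle x\rangle^{\alpha-\beta}$ belongs to $L^r$ for $2\le r<d/\alpha$, so $u_*\in C([0,T];L^r)$ by dominated convergence. Interpolation with property 4 gives $u_*\in C([0,T];H^s)$ for $s<s_c$. By (4.9), $u$ has the same continuity, and $u(0)=u_0$.

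On compact subintervals of $(0,T]$, $u$ is bounded and $F(u)\in L^\infty_tL^2$. Hence $\frac d{dt}\|u\|_2^2=2\operatorname{Im}\int F(u)\bar u=0$, and mass is conserved.

Now let $s_c>1$. Then $p+1<d/\alpha$, so $u\in C([0,T];H^1\cap L^{p+1})$. Denote spatial mollification by a subscript $\delta$. For $t>0$,
$$\frac d{dt}E(u_\delta)=\operatorname{Re}\langle F(u_\delta)-F(u)_\delta,\partial_tu_\delta\rangle.$$
The first entry is bounded in $H^1$ and tends to zero in $L^2$, hence weakly in $H^1$. The second converges strongly in $H^{-1}$. The bounds are locally uniform in $t>0$, so $E(u)$ is constant on $(0,T]$ by dominated convergence. By continuity it equals $E(u_0)$. ∎

## 5. Proof of Theorem 3

### 5.1. Inside the light cone

Apply Proposition 4 in case (W) with $\sigma=n+1$. In this section put
$$\mu=1/h,\qquad\zeta=\alpha+i\mu,\qquad\lambda=\sigma-\sigma_0=n+\tfrac32-s_c.$$
In the cone $|x|<t$, use the coordinates $t=s\cosh hr$, $|x|=s\sinh hr$. Then $\partial_t^2-\Delta=\partial_s^2+\frac ds\partial_s-s^{-2}\Delta_{\mathbb H^d}$. For a real spherical harmonic $\mathcal Y\neq0$ of degree $\ell$, this gives
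$$(\partial_t^2-\Delta)\left(s^{\lambda-\zeta}Z\mathcal Y\right)=-\mu^2s^{\lambda-\zeta-2}(\mathcal D_{\sigma_0+\lambda,\ell}Z)\mathcal Y.$$
The same identity holds with $\lambda=\ell=0$. Hence
$$U=\mu^\alpha s^{-\zeta}P(r)=:t^{-\zeta}Q(x/t)$$
solves (NLW) in the cone, and $s^{\lambda-\zeta}Z\mathcal Y=:t^{\lambda-\zeta}W(x/t)$ solves the linearized equation there.

Let $y=x/t$ and $\omega=(1-|y|)^{-1}$, so that $\omega\asymp\gamma^2$. By (2.1), all $r$-derivatives of $P$ and $Z$ obey the same upper bounds as $P$ and $Z$. Since $\partial_{|y|}=\mu\cosh^2(hr)\,\partial_r$, we obtain on $B$
$$|Q|\asymp1,\qquad|\nabla^jQ|\lesssim\omega^j,\qquad|\nabla^jW|\lesssim\omega^{j-n-1}.\tag{5.1}$$

### 5.2. Extension to a finite-energy solution

Write $U=|x|^{-\zeta}q(z)$ with $z=t/|x|$, and put $\kappa=\frac{d-1}2-\zeta$. Then $\operatorname{Re}\kappa=\sigma_0>\frac12$. With $G(q)=F(q)+\zeta(d-2-\zeta)q$, equation (NLW) becomes
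$$((1-z^2)q')'+2\kappa zq'+G(q)=0.\tag{5.2}$$
For $z\ne1$ this is equivalent to
$$\left(|1-z^2|^{1-\kappa}q'\right)'=-\operatorname{sgn}(1-z^2)\,|1-z^2|^{-\kappa}G(q).$$
Fix $\nu\in(\frac12,\min(1,\sigma_0))$. Since $q$ is bounded on $(1,2]$, integration gives $|q'|\lesssim(z-1)^{\nu-1}$ there. In particular the limit $q(1)$ exists.

On an interval $[z_0,1]$, solve
$$q(z)=q(1)+\int_z^1(1-z_1^2)^{\kappa-1}\int_{z_0}^{z_1}(1-z_2^2)^{-\kappa}G(q(z_2))\,dz_2\,dz_1.$$
For bounded $q$, the outer integrand is $O((1-z_1)^{\nu-1})$, uniformly in $z_0\ge0$. So the contraction principle applies in $C[z_0,1]$ when $z_0$ is close to $1$.

The solution continues to $z=0$. Indeed, on $[0,z_0]$ the derivative of
$$\tfrac12(1-z^2)|q'|^2+\tfrac1{p+1}|q|^{p+1}+|q|^2$$
is bounded in absolute value by a constant times this same quantity.

The extended function $q$ is continuous, and $|q'|\lesssim|1-z|^{\nu-1}$ near $z=1$. Thus $q\in H^1_{\rm loc}$, and $(1-z^2)q'\to0$ at $z=1$. So (5.2) holds in distributions across $z=1$, and $U$ solves (NLW) on $(0,\infty)\times\mathbb R^d$.

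The energy of $U$ in $|x|\le2t$ equals $Ct^{2(s_c-1)}$, which tends to zero with $t$. On $|x|\ge2t$ we have $|U|\lesssim|x|^{-\alpha}$ and $|\nabla_{t,x}U|\lesssim|x|^{-\alpha-1}$, so dominated convergence applies there. Hence $(U,U_t)$ is continuous in the local energy space up to $t=0$, with data
$$\left(q(0)|x|^{-\zeta},\ q'(0)|x|^{-\zeta-1}\right).$$

Multiply these data by $\chi(x/3)$. In the region $|x|\ge1+t$, the radial problem is a one-dimensional wave equation with smooth coefficients, smooth data and a $C^1$ nonlinearity. For a short time it has a $C^2$ solution, which vanishes for large $|x|$. By finite speed of propagation, this solution equals $U$ on $1+t\le|x|\le3-t$. Gluing gives a compactly supported solution $u_*$ which is continuous in the energy space on $[0,T]$ and equals $U$ on $|x|\le t$.

### 5.3. Perturbations supported in the cone

We seek $u=u_*+w$ with $w$ supported in $|x|\le t$. Write
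$$(w,w_t)=(t^{-\zeta}w_1,t^{-\zeta-1}w_2)(\tau,y),\qquad\tau=\log t.$$
We work in $H^{n+1}_0(B)\times H^n_0(B)$, extending functions by zero.

By finite speed of propagation, the free wave equation defines a strongly continuous semigroup $S_0$ on this space. Conservation of the $\dot H^{n+1}\times\dot H^n$ norm and Poincaré's inequality give
$$\|S_0(\tau)\|\lesssim e^{(n+1-s_c)\tau}=e^{(\lambda-1/2)\tau}.$$
The operator $\mathcal B(w_1,w_2)=(0,-F'(Q)w_1)$ is compact, by Rellich's theorem, (3.1) and (5.1). By the formula (4.2), the linearized semigroup $S$ has $S(1)-S_0(1)$ compact.

By (5.1), the pair $(W,(\lambda-\zeta)W-y\cdot\nabla W)$ belongs to the space. It is an eigenvector of $S(1)$ with eigenvalue $e^\lambda$. Finally, Lemma 7 with $\mathfrak m=1$ applies to $\mathcal N=(0,-N_Q(w_1))$.

Lemma 6 gives a continuum of distinct solutions, with
$$\|(w,w_t)(t)\|_{H^{n+1}\times H^n}\lesssim t^{\lambda+s_c-n-1}=t^{1/2}.$$
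All of them are continuous in the energy space and have the same data as $u_*$. Locally uniformly in $t>0$ they are bounded and compactly supported, so $F(u)\in L^\infty_{\rm loc}((0,T];L^2)$. The linear energy identity and the chain rule show that the energy is constant on $(0,T]$. By continuity it is constant on $[0,T]$. ∎

## 6. Proof of Corollary 2

**Supercritical powers.** Theorem 1 gives distinct energy-conserving weak solutions on $[0,T]$. Continue them for $t>T$ and $t<0$ by the existence theorem recalled in Section 1. This gives distinct global weak solutions with $E(t)\le E(0)$.

If $p$ is an odd integer and $v\in C_c^\infty$, then
$$v+\chi(x/\delta)\left(A|x|^{-\alpha-2i\mu}-v\right)$$
is admissible. Since $d\ge3$ and $s_c>1$, it converges to $v$ in $H^1\cap L^{p+1}$ as $\delta\to0$. This proves density.

**Subcritical and critical powers.** For $p<\frac{d+2}{d-2}$, uniqueness is proved in [GV, Ka]. For $p=\frac{d+2}{d-2}$, the argument of [CHS] works in every dimension, and we include it. We use the fact that every $H^1$ datum has a global energy-conserving solution in $C(\mathbb R;H^1)$ [CKSTT, RV, Vi].

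Let $u$ be a weak solution on $[0,T]$, and let $\delta>0$ be small. Choose $t_0$ with $E(u(t_0))>\sup_tE(u(t))-\delta$. Let $v$ be the global continuous solution with $v(t_0)=u(t_0)$. The set of times at which $u=v$ is closed and nonempty.

If $t_1$ belongs to this set, then $E(u(t_1))=E(u(t_0))$. Weak continuity and lower semicontinuity of the $L^{p+1}$ norm give
$$\limsup_{t\to t_1}\|\nabla(u(t)-u(t_1))\|_2^2\le2\delta.$$
So on a short interval $I$ around $t_1$, each of $u$ and $v$ is the sum of a fixed bounded function and a function of size $O(\delta^{1/2})$ in $L^\infty_tL^{p+1}$.

Let $\|\cdot\|$ be the norm of $L^\infty(I;L^2)\cap L^2(I;L^{2d/(d-2)})$, which is finite for $u-v$. The endpoint Strichartz estimate [KeT] and Hölder's inequality give
$$\|u-v\|\le\left(C_d\,\delta^{(p-1)/2}+C_{t_1,\delta}|I|\right)\|u-v\|.$$
Hence $u=v$ near $t_1$, and by connectedness on all of $[0,T]$. Thus every weak solution lies in $C_tH^1$. The same estimate shows that two such solutions with equal data coincide. ∎
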